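\documentclass[leqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\swapnumbers
\newtheorem{thm}[subsection]{Theorem}
\newtheorem{prop}[subsection]{Proposition}
\newtheorem{lem}[subsection]{Lemma}
\newtheorem{cor}[subsection]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[subsection]{Definition}
\newtheorem{rem}[subsection]{Remark}
\newtheorem{art}[subsection]{}
\numberwithin{equation}{subsection}

\newcommand{\R}{\mathbf R}
\newcommand{\Q}{\mathbf Q}
\newcommand{\Z}{\mathbf Z}
\newcommand{\bA}{\mathbf A}
\newcommand{\bB}{\mathbf B}
\newcommand{\bP}{\mathbf P}
\newcommand{\sH}{\mathscr H}
\newcommand{\sO}{\mathscr O}
\newcommand{\sY}{\mathscr Y}
\newcommand{\an}{{\mathrm{an}}}
\newcommand{\perf}{{\mathrm{perf}}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Res}{Res}

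\title[On integral plurisubharmonic functions]{On integral plurisubharmonic functions in non-archimedean analytic geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a locally bounded plurisubharmonic function on a normal boundaryless Berkovich space over a discretely valued field is piecewise linear as soon as its values at divisorial points have bounded denominators. There is no restriction on the dimension or on the residue characteristic. It follows that a semipositive metric in Zhang's sense is a model metric exactly when its local heights have bounded denominators. We also obtain a criterion for the existence of Zariski decompositions in any characteristic. The main tools are the variation of the energy in a family of lines and a lifting theorem for continuous families of discs.
\end{abstract}

\keywords{Berkovich spaces, model metrics, plurisubharmonic functions, b-divisors}
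\subjclass{Primary 14G40; Secondary 14C20, 32P05, 32U05}

\maketitle

\section{Introduction}

Let $k$ be a complete discretely valued field and let $L$ be a line bundle on a projective variety $X$ over $k$. A model of $(X,L)$ over the valuation ring induces a metric on $L$. The local height of a closed point $x$ for this metric, measured with the normalized valuation of $k(x)$, is an intersection multiplicity. It is therefore an integer, or a rational number with bounded denominator if we start from a model of a power of $L$. Many metrics of Diophantine interest do not come from models. They are \emph{semipositive} in the sense of Zhang \cite{Zha}, that is, uniform limits of metrics induced by nef models, and integrality may be lost in the limit. This happens for the N\'eron function of a Tate curve, which is quadratic along the skeleton.

In the local theory, model metrics are replaced by piecewise linear (PL) functions. Gubler and Rabinoff \cite{GR}, extending work of Gubler and Martin \cite{GM}, proved that a PL function is semipositive if it is so on every curve, or if it is a pointwise limit of semipositive PL functions. These results recognize the semipositive functions among the PL functions. They do not help with a function which is known only as a limit, such as an envelope or a canonical metric, since then piecewise linearity is itself the question.

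In this paper, we solve the complementary problem of recognizing the PL functions among the plurisubharmonic ones. We prove that the loss of integrality is the only obstruction.

\subsection*{Integral functions}
Let $X$ be a good strictly $k$-analytic space. Following the point of view of \cite{BFJ,BJ,GR,Wu}, we call a function \emph{plurisubharmonic} (\emph{psh}) if it is locally a decreasing limit of semipositive $\Q$-PL functions. We say that $u\colon X\to\R$ is \emph{integral} if
\[ u(x)\in\log|\sH(x)^\times|\qquad\text{for every divisorial point }x\in X, \]
and that $u$ has \emph{bounded denominators} if locally some positive integer multiple of $u$ is integral. The terminology is recalled in Section~\ref{sec:prelim}.

\begin{thm}\label{intro:main}
Let $u$ be a locally bounded psh function on a normal boundaryless strictly $k$-analytic space. Then $u$ is $\Q$-PL if and only if it has bounded denominators. In this case $u$ is semipositive.
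\end{thm}

This is proved in Theorem~\ref{thm:main}. Note that continuity is part of the conclusion.

The prototype is a theorem of Kedlaya \cite[Theorem 2.3.2]{Ked09}, developed further by Kedlaya and Tynan \cite{KT}: a convex function with integral values at rational points is polyhedral. This is the toric case of Theorem~\ref{intro:main}. In general it controls $u$ on each simplex of a skeleton, but it does not show that a single model suffices. On curves this last step is an exercise in intersection theory (compare Proposition~\ref{prop:line}, and \cite{FJ} for plane singularities). In higher dimensions, one has to deal with non-Abhyankar points. A finiteness theorem of this kind is known for one particular function in characteristic zero, the irregularity of a flat meromorphic connection, by the work of Kedlaya \cite{Ked11,Ked21} and Mochizuki \cite{Moc}. Also related is Birkar's theorem \cite{Bir} on the descent of nef divisors to bounded models. It uses the minimal model program in characteristic zero, and it starts from divisors which are already Cartier on some model.

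\subsection*{Model metrics}
For continuous functions, it is enough to test integrality at closed points. This gives the following characterization of model metrics (Corollary~\ref{cor:metric}).

\begin{thm}\label{intro:metric}
Let $L$ be a line bundle on a normal projective variety $X$ over $k$, with a continuous metric which is semipositive in the sense of Zhang. The metric is a model metric if and only if there is an integer $N\geq1$ such that $\|s\|^N\in|k(x)^\times|$ for every closed point $x$ and every nonzero $s\in L(x)$.
\end{thm}

In particular, a uniform limit of metrics induced by nef models of one fixed power of $L$ is again a model metric. We also get a descending chain condition for semipositive $\Z$-PL functions (Corollary~\ref{cor:dcc}).

\subsection*{Zariski decompositions}
Taking $k=F(\!(t)\!)$, we obtain a criterion for a b-divisor to be Cartier (Theorem~\ref{thm:bdiv}). Its main interest lies in positive characteristic, as no resolution of singularities is needed. Here we state only the following consequence (Corollary~\ref{cor:zariski}).

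\begin{thm}\label{intro:zariski}
A big divisor $D$ on a smooth projective variety $X$ over an algebraically closed field has a rational Zariski decomposition on some birational model if and only if its asymptotic orders of vanishing along the prime divisors over $X$ are rational numbers with a common denominator.
\end{thm}

\subsection*{The lifting theorem}
We prove Theorem~\ref{intro:main} by induction on the dimension. As in \cite{Ked11}, we fiber the space in lines, and the difficulty is to exclude points of type $4$ in the fibers. On each line, the function takes the form
\[ y\longmapsto\sum_{i=1}^d\log\max(|y-s_i|,r_i), \]
so it is described by $d$ discs moving over the base. The radii and the mutual distances of these discs can be read off from a fiberwise energy. This energy is psh on the base and has bounded denominators, so it is PL by induction. It remains to find algebraic centers for the discs. They are provided by Theorem~\ref{thm:lifting}: a continuous family of discs of radius one, which has an algebraic center over each divisorial point, has algebraic centers locally on an alteration of the base. In residue characteristic $p$, this combines a perfectoid tower with Smith's theorem on the tight closure of parameter ideals.

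\begin{rem}
Theorem~\ref{intro:main} fails for spaces with boundary, and it fails over $\mathbf C_p$ (Remark~\ref{rem:sharp}). Our proof uses the approximation of $u$ by PL functions. It does not address functions which are only assumed to be subharmonic on curves, as in \cite{GR2}.
\end{rem}

\section{Preliminaries}\label{sec:prelim}

\subsection{General notation and conventions}
The field $k$ is complete with respect to a nontrivial discrete valuation. It has valuation ring $k^\circ$, uniformizer $\pi$ and residue field $\tilde k$. We fix an algebraically closed, spherically complete extension $\Omega$ of $k$ with $|\Omega^\times|=\R_{>0}$. We take it large enough to contain a copy of $\sH(x)$ for every point $x$ of every analytic affine space over $k$. The closed disc in $\Omega$ with center $z$ and radius $t$ is denoted by $D(z,t)$. Decreasing limits are pointwise limits of decreasing nets.

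\subsection{Non-Archimedean geometry}
All analytic spaces are good and strictly analytic \cite{Ber90,Ber93}. We write $\bB^n$ for the closed unit polydisc and $\bB^n_\theta$ for the closed polydisc of radius $\theta$. If $b$ is an $\Omega$-valued point lying over $x\in X$, then $\sH(b)\subset\Omega$ denotes the image of $\sH(x)$.

Let $X$ be normal of pure dimension $n$. A point $x$ is \emph{divisorial} if the residue field of $\sH(x)$ has transcendence degree $n$ over $\tilde k$. Equivalently, $x$ reduces to a generic point of the special fiber of a normal formal model of an affinoid neighborhood. Divisorial points are dense, their fields $\sH(x)$ are discretely valued, and they include the Shilov points of all strictly affinoid domains. They are preserved under images and preimages by finite morphisms between spaces of pure dimension $n$, and by dominant generically finite morphisms of varieties.

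\subsection{PL functions}\label{sub:PL}
A function is \emph{$\Z$-PL} if it is G-locally of the form $\log|f|$ with $f$ invertible. It is \emph{$\Q$-PL} if locally a positive integer multiple is $\Z$-PL. These classes are stable under maxima and minima. For semipositivity we refer to \cite[Section 7]{GJR} and \cite{GM}. A \emph{Fubini--Study function}, or \emph{FS function}, on $X$ is a function
\[ \tfrac1m\log\max(|f_1|,\dots,|f_l|), \]
where $m\geq1$ and $f_1,\dots,f_l\in\sO(X)$ have no common zero. FS functions are semipositive $\Q$-PL functions. They are stable under pullback, sums, maxima and positive rational multiples. We use the following facts on a strictly affinoid space $V$.
\begin{enumerate}
\item An FS function does not change under small perturbations of the $f_i$.
\item Every $\Q$-PL function is a difference of two FS functions.
\item Every semipositive $\Q$-PL function is a uniform limit of FS functions. In particular, it attains its maximum on the Shilov boundary.
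\end{enumerate}
The first is clear. A $\Q$-PL function comes from a vertical $\Q$-Cartier divisor on an admissible blowup of an affine formal model, and this divisor is relatively nef if the function is semipositive \cite[Sections 5 and 7]{GJR}. Relatively ample vertical divisors exist and give FS functions. Adding a large multiple of one proves (2), and adding small multiples proves (3).

\subsection{Plurisubharmonic functions}
A function $u\colon X\to\R$ is \emph{psh} if every point has a strictly affinoid neighborhood on which $u$ is a decreasing limit of semipositive $\Q$-PL functions. By \ref{sub:PL}(3), and after adding small constants in $\Q\log|\pi|$, it is equivalent to ask for a decreasing limit of FS functions. In the same way, a locally uniform limit of semipositive $\Q$-PL functions is psh. A psh function is upper semicontinuous.

The next lemma is an elementary form of Kiselman's minimum principle \cite{Kis}.

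\begin{lem}\label{lem:kiselman}
Let $\Phi\colon X\times\R\to\R$ be a decreasing limit of functions of the form
$(x,\tau)\mapsto\frac1m\max_i(\log|c_i(x)|+l_i\tau)$, with finitely many $c_i\in\sO(X)$ and $l_i\in\Z$. Let $j\in\Z$. If the function $x\mapsto\inf_\tau(\Phi(x,\tau)-j\tau)$ is real valued, then it is a decreasing limit of FS functions.
\end{lem}

\begin{proof}
For finitely many $a_i\in\R\cup\{-\infty\}$ and $e_i\in\Z$, we have
\begin{equation}\label{eq:LP}
\inf_\tau\max_i(a_i+e_i\tau)=\max\Bigl(\max_{e_i=0}a_i,\ \max_{e_i<0<e_{i'}}\frac{e_{i'}a_i-e_ia_{i'}}{e_{i'}-e_i}\Bigr).
\end{equation}
Apply this with $a_i=\log|c_i|$ and $e_i=l_i-mj$, and exchange the infimum over $\tau$ with the infimum over the net.
\end{proof}

\begin{lem}\label{lem:invariant}
Let $Y\to V$ be a finite surjective morphism of connected normal strictly affinoid spaces. Assume that the extension of fraction fields is normal, with automorphism group $G$. Then $G$ acts transitively on the fibers, and every $G$-invariant FS function on $Y$ is the pullback of an FS function on $V$.
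\end{lem}

\begin{proof}
Transitivity follows from \cite[Proposition 1.3.5]{Ber90}. Let $q$ be the inseparable degree and let $f\in\sO(Y)$. The polynomial $\prod_{\gamma\in G}(T-\gamma f)^q=T^e+c_1T^{e-1}+\dots+c_e$ has coefficients in $\sO(V)$, and $\max_\gamma|\gamma f|=\max_i|c_i|^{1/i}$. An invariant FS function is the maximum of its conjugates, so the claim follows.
\end{proof}

\begin{lem}\label{lem:selection}
Let $h_1,\dots,h_m$ be $\Q$-PL functions on a normal strictly affinoid space $V$. If $u$ is continuous and $u(x)\in\{h_1(x),\dots,h_m(x)\}$ for all $x\in V$, then $u$ is $\Q$-PL.
\end{lem}

\begin{proof}
Sorting pointwise, we may assume $h_1\geq\dots\geq h_m$. Then $u-h_m$ is the sum of the continuous functions $\min(\max(u,h_{j+1}),h_j)-h_{j+1}$. We are thus reduced to the case where $u(x)\in\{0,h(x)\}$ for a $\Q$-PL function $h\geq0$.

Let $h$ be given by an effective $\Q$-Cartier divisor $D$ on a normal formal model. The tube of its support is $\{h>0\}$, which is the disjoint union of the open sets $\{u>0\}$ and $\{u<h\}$. The tube of a connected closed subset $Z$ of the special fiber is connected. Indeed, by \cite[Theorem 7.4.1]{dJ95}, the functions bounded by $1$ on the tube are the functions on the formal completion along $Z$. Hence $u$ is given by the sum of some of the connected components of $D$.
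\end{proof}

\section{The lifting theorem for families of discs}\label{sec:lifting}

In this section, we assume that $\tilde k$ is algebraically closed.

\begin{art}[Charts]\label{art:charts}
A \emph{chart} is a normal domain $A$, flat and of finite type over $k^\circ$, in which $\pi$ is not a unit. Let $\hat A$ be its $\pi$-adic completion and let $U(A)$ be the Berkovich spectrum of $\hat A[1/\pi]$. The set of $\Omega$-valued points of $U(A)$ is the set $A(\Omega^\circ)$ of $k^\circ$-homomorphisms $A\to\Omega^\circ$.

A \emph{chart over $A$} is a chart $A'\supset A$ with $\Frac(A')$ finite over $\Frac(A)$. A \emph{covering} of $A$ is a finite family of charts over $A$ such that every point of $A(\Omega^\circ)$ lifts to one of them. Finitely many affine open sets covering the special fiber of a normal alteration give a covering. So does adjoining a root of a monic polynomial. In such constructions we tacitly pass to normalized irreducible components and discard the rings in which $\pi$ is a unit.

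Let $h$ be a $\Q$-PL function on $U(A)$. Then there is a covering such that, on each member $A'$, we have $h=\log|\gamma|$ for a unit $\gamma$ of $A'[1/\pi]$. To see this, use \ref{sub:PL} to write $mh=\log\max_i|f_i|-\log\max_j|g_j|$ with nonzero $f_i,g_j\in A[1/\pi]$. Cover $A$ by the rings $A[f_i/f_a,\pi^M/f_a,g_j/g_c,\pi^M/g_c]$, with $M$ large and $a,c$ varying, and adjoin an $m$-th root of $\pi^{mM'}f_a/g_c$ with $M'$ large. The $\Omega^\circ$-points of the rings $A'[\gamma^{-1}]$ then map onto $\{b\in A(\Omega^\circ)\mid h(b)\geq0\}$.
\end{art}

We think of a map $s\colon A(\Omega^\circ)\to\Omega$ as the family of discs $D(s(b),1)$.

\begin{defn}
The map $s$ is \emph{approximable} if, for every $x\in U(A)$ and every $\lambda>1$, there are an open neighborhood $W$ of $x$ in $U(A)$ and a nonconstant monic $Q\in\sO(W)[T]$ such that, for each $b$ lying over $W$, all roots of $Q_b$ are in $D(s(b),\lambda)$. It is \emph{exact} if $D(s(b),1)$ contains an element algebraic over $\sH(b)$ whenever $b$ lies over a divisorial point.
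\end{defn}

Both properties are preserved by pullback to a chart over $A$.

\begin{thm}[Lifting Theorem]\label{thm:lifting}
Let $s\colon A(\Omega^\circ)\to\Omega$ be approximable and exact. Then there is a covering of $A$ such that, for each member $A'$, some $\sigma\in A'[1/\pi]$ satisfies $|\sigma(b)-s(b)|\leq1$ for all $b\in A'(\Omega^\circ)$.
\end{thm}

We will first find centers for the discs of any radius $\lambda>1$ in an infinite tower over $A$. Then we use exactness to reach the radius $1$.

\begin{art}[Coordinates]\label{art:coordinates}
By de Jong's theorem \cite[Theorem 6.5]{dJ96}, we may assume that $A$ is regular and that its special fiber is supported on a divisor with strict normal crossings. At a closed point of the special fiber, choose regular parameters $z_1,\dots,z_n$ such that $\pi$ is a unit times $\varpi=\prod z_i^{a_i}$. Consider
\begin{equation}\label{eq:etale}
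\tilde k[Z_1,\dots,Z_n]/\textstyle(\prod Z_i^{a_i})\longrightarrow A/\pi,\qquad Z_i\mapsto z_i.
\end{equation}
This map is surjective on completed local rings. Both of these are quotients of regular local rings of dimension $n$ by an element of order $\sum a_i$. They have the same Hilbert--Samuel function, so the surjection is bijective. After passing to a Zariski covering, we may therefore assume that \eqref{eq:etale} is \'etale, that $\pi/\varpi\in A^\times$, and that $\Spec(A/\pi)$ is connected.

Let $q$ run through the powers of $p=\operatorname{char}\tilde k$ if $p>0$, and through the powers of $2$ otherwise. Put
\[ A_q=A[Z_1,\dots,Z_n]/(Z_i^q-z_i),\qquad A_\infty=\varinjlim A_q, \]
and write $z_i^{1/q}$ for the class of $Z_i$. We use the notation $U(A_q)$ and $A_q(\Omega^\circ)$ as for charts. If $a_i>0$, then $z_i^{1/q}$ is a nonzerodivisor and $A_q/z_i^{1/q}$ is smooth over $\tilde k$. Hence $\hat A_q$ is regular. It is therefore the ring of functions bounded by $1$ on $U(A_q)$, and the Shilov points of $U(A_q)$ correspond to the generic points of the special fiber.

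If $p>0$, we lift \eqref{eq:etale} to an \'etale $\tilde k[Z_1,\dots,Z_n]$-algebra $R$, which we may take to be a domain. Its perfection is obtained by adjoining the $p$-power roots of the $Z_i$. Writing $\varpi$ also for $\prod Z_i^{a_i}$, we get an isomorphism
\begin{equation}\label{eq:tilt}
A_\infty/\varpi\cong R_\perf/\varpi
\end{equation}
which respects the roots $\varpi^{1/q}$.

An approximable map is bounded, by compactness of $U(A)$. Choose $g=\varpi^M$ with $M\geq1$ and $|gs|\leq1$, and replace $s$ by $gs$. From now on, $s$ has values in $\Omega^\circ$ and our discs have the constant radius $|g|=|\pi|^M$. We put $g_q=g^{1-1/q}$.
\end{art}

\begin{lem}\label{lem:gluing}
Let $h\in A_q$ be a monomial in those $z_i^{1/q}$ with $a_i>0$, and let $s'\colon A_q(\Omega^\circ)\to\Omega^\circ$ be a map. Assume that $U(A_q)$ is covered by open sets $W$ carrying functions $f_W\in\sO(W)$ with $|f_W-s'|\leq|h|$. Then there is $\sigma\in A_q$ with $|\sigma-s'|\leq|h|$ everywhere.
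\end{lem}

\begin{proof}
For $h=1$, take $\sigma=0$. It is enough to treat $h=z_i^{1/q}$. Indeed, if $z_i^{1/q}$ divides $h$ and $|\sigma-s'|\leq|z_i^{1/q}|$, we replace $s'$ by $(s'-\sigma)/z_i^{1/q}$ and argue by induction on the degree of $h$.

Refine the open covering by finitely many strictly affinoid domains. They come from open subsets of a normalized admissible blowup $\mathfrak Y$ of $\operatorname{Spf}(\hat A_q)$. Since $|f_W|\leq1$ and $|f_W-f_{W'}|\leq|h|$, the $f_W$ glue to a section of $\sO_{\mathfrak Y}/h$. Restrict this section to the strict transform of $\Spec(A_q/h)$. The strict transform is proper and birational over this normal scheme, so we obtain an element of $A_q/h$. Let $\sigma\in A_q$ be a lift.

The functions $\log\max(|f_W-\sigma|/|h|,1)$ glue to a function $\psi$ on $U(A_q)$. It is locally FS, hence semipositive. It vanishes at the Shilov points where $|h|<1$, by the choice of $\sigma$, and trivially at the other Shilov points. By \ref{sub:PL}(3), we have $\psi=0$.
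\end{proof}

\begin{lem}\label{lem:almost}
For every $q$, there is $\sigma_q\in A_\infty$ with $|\sigma_q-s|\leq|g_q|$ on $A_\infty(\Omega^\circ)$.
\end{lem}

\begin{proof}
Choose $\lambda>1$ with $\lambda^3|g|\leq|g_q|$. Let $x$ be a point of the compact space $U_\infty=\varprojlim U(A_{q'})$ and let $K$ be its completed residue field. Every finite extension $K'/K$ contains an element $w$ of trace $1$ with $|w|\leq\lambda$. This is obvious if $p=0$. If $p>0$, then \eqref{eq:tilt} shows that $\hat A_\infty[1/\pi]$ is a perfectoid Tate ring. Hence $K$ is a perfectoid field (\cite[Section 6]{Sch}, \cite[Lecture 6]{SW}), and the image of $K'^\circ$ under the trace contains the maximal ideal of $K^\circ$ \cite[Section 6.6]{GaRa}.

Let $Q$ be the polynomial given by approximability at the image of $x$ in $U(A)$. Let $K'$ be its splitting field over $K$ and let $\alpha$ be a root. Any two roots are within $\lambda|g|$ of each other. So $f=\operatorname{Tr}(w\alpha)\in K$ is within $\lambda^2|g|$ of every root, and
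\[ |Q(f)|<(\lambda^3|g|)^{\deg Q}. \]
After a small perturbation, $f$ is a quotient of two elements of some $A_{q'}$, with denominator not vanishing at $x$. The inequality then persists on a neighborhood of $x$. At each point of this neighborhood, some root of $Q$ is within $\lambda^3|g|$ of $f$, and hence $|f-s|\leq|g_q|$. Finitely many such neighborhoods cover $U_\infty$, and they come from an open covering of one $U(A_{q'})$ with $q'\geq q$. Now apply Lemma~\ref{lem:gluing}.
\end{proof}

\begin{art}[Trapped sequences]\label{art:trapped}
Let $p>0$. Let $S$ be a ring with a nonzerodivisor $g$ and compatible roots $g^{1/q}$, and put $g_q=g^{1-1/q}$. A \emph{$g$-sequence} is a sequence $(\sigma_q)$ in $S$ with $\sigma_{q'}\equiv\sigma_q\pmod{g_q}$ for $q'\geq q$. Lemma~\ref{lem:almost} produces a $g$-sequence in $A_\infty$. We say that $(\sigma_q)$ is \emph{trapped} by a monic $Q\in S[T]$ of degree $e\geq1$ if
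\begin{equation}\label{eq:trap}
Q(\sigma_q+g_qT)\in g_q^e\,S[T]\qquad\text{for all }q.
\end{equation}
If $S$ is the valuation ring of a complete field, this says that all roots of $Q$ are within $|g_q|$ of $\sigma_q$. The condition for one $q$ implies it for all smaller $q$, and it depends only on the data modulo $g^e$.

Given $q_0$, the \emph{rescaled sequence} $((\sigma_{qq_0}-\sigma_{q_0})/g_{q_0})_q$ is a $g^{1/q_0}$-sequence. The map $Q\mapsto g_{q_0}^{-e}Q(\sigma_{q_0}+g_{q_0}T)$ is a bijection between the polynomials of degree $e$ trapping the two sequences.
\end{art}

\begin{lem}\label{lem:transfer}
Let $S,S'$ be rings, each with a nonzerodivisor $\varpi$ and compatible roots $\varpi^{1/q}$, and let $S/\varpi\cong S'/\varpi$ respect these roots. Let $g=\varpi^c$ with $c\in\Z[1/p]$ and $0<c\leq1/2$. If two $g$-sequences in $S$ and $S'$ agree modulo $\varpi$ and one is trapped, then so is the other.
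\end{lem}

\begin{proof}
Suppose that one is trapped by a polynomial of degree $e$, and rescale both with some $q_0\geq e$. The rescaled sequences agree modulo $\varpi/g_{q_0}$, hence modulo $g$. For them, condition \eqref{eq:trap} depends only on the data modulo $g^{e/q_0}$, which divides $g$. So we can transport a trapping polynomial through the isomorphism.
\end{proof}

We now use two results on tight closure. Let $R$ be a domain of finite type over a perfect field of characteristic $p$, and let $R^+$ be its integral closure in an algebraic closure of $\Frac(R)$. The tight closure $I^*$ of an ideal $I$ consists of those $h$ for which some $c\neq0$ satisfies $ch^q\in I^{[q]}$ for all large $q$. First, $IR^+\cap R\subset I^*$, and there is a \emph{test element} $c\neq0$ with $cI^*\subset I$ for all $I$ \cite{HH}. Second, Smith's theorem \cite{Smi} states that $I^*=IR^+\cap R$ if $I$ is generated by parameters. This applies to an ideal of height two with two generators.

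\begin{lem}\label{lem:smith}
Let $R$ be as above and normal, and let $g\in R_\perf$ be nonzero. Let $\Sigma\subset R_\perf$ be the complement of the union of the minimal primes over $g$. If a $g$-sequence in $R_\perf$ is trapped over $\Sigma^{-1}R_\perf$, then it is trapped over $R_\perf$.
\end{lem}

\begin{proof}
We may assume that $g$ is not a unit and, replacing $R$ by some $R^{1/q}$, that $g\in R$. A height one prime of a finite normal extension of $R$ contracts to a height one prime of $R$. So it either avoids $g$ or avoids $\Sigma\cap R$. This gives
\begin{equation}\label{eq:krull}
\Sigma^{-1}R^+\cap R^+[1/g]=R^+.
\end{equation}
Write a root of the trapping polynomial as $h/f$ with $h\in R^+$ and $f\in\Sigma\cap R$. By \eqref{eq:trap}, the element $(h/f-\sigma_q)/g_q$ lies in $\Sigma^{-1}R^+$. Hence $h-f\sigma_q\in g_qR^+$ by \eqref{eq:krull}. Thus $g^{1/q}h\in(f,g)R^+$, and so
\[ gh^q\in(f^q,g^q)R^+\qquad\text{for all }q. \]
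Let $R'\subset R^+$ be a finite normal extension of $R$ containing $h$, with test element $c$. Then $cgh^q\in(f^q,g^q)R'$ for all $q$, so $h$ is in the tight closure of $(f,g)R'$. This ideal has height two or is the unit ideal. By Smith's theorem, $h\equiv f\sigma\pmod{gR^+}$ for some $\sigma\in R^+$.

It follows that $f(\sigma-\sigma_q)\in g_qR^+$, and so $\sigma-\sigma_q\in g_qR^+$ by \eqref{eq:krull}. The same holds for all conjugates of $\sigma$ over $\Frac(R_\perf)$. As $R_\perf$ is integrally closed, the minimal polynomial of $\sigma$ traps the sequence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lifting}]
We keep the notation of \ref{art:coordinates} and Lemma~\ref{lem:almost}.

Suppose first that $p=0$. The normalized trace from $A_{q'}$ to $A$ averages over the lifts of a point, so we may assume $\sigma_q\in A$. The finitely many Shilov points of $U(A)$ have discrete value groups. If $q$ is large and $q'\geq q$, the bound $|\sigma_{q'}-\sigma_q|\leq|g_q|$ therefore gives $|\sigma_{q'}-\sigma_q|\leq|g|$ at these points, and so everywhere. Letting $q'\to\infty$, we get $|\sigma_q-s|\leq|g|$.

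Now let $p>0$. We claim that $(\sigma_q)$ is trapped over $A_\infty$. Let $\eta$ run through the points of $U_\infty$ over the Shilov points of $U(A)$. There is exactly one over each Shilov point, as $A_q/\pi$ is purely inseparable over $A/\pi$. Choose $b\in A_\infty(\Omega^\circ)$ over $\eta$. By exactness, $D(s(b),|g|)$ contains an element algebraic over $\sH(\eta)$. Its minimal polynomial traps $(\sigma_q)$ over $\sH(\eta)^\circ$. Taking powers to make the degrees equal, we see that $(\sigma_q)$ is trapped over $S=\prod_\eta\sH(\eta)^\circ$.

To prove the claim, we may rescale the sequence and assume that $g^2$ divides $\varpi$. The ring $S/\varpi$ is the localization of $A_\infty/\varpi$ at its minimal primes. By \eqref{eq:tilt}, it is isomorphic to $\Sigma^{-1}R_\perf/\varpi$. Lift the classes of the $\sigma_q$ modulo $\varpi$ to $R_\perf$, where they again form a $g$-sequence. This sequence is trapped over $\Sigma^{-1}R_\perf$ by Lemma~\ref{lem:transfer}, and hence over $R_\perf$ by Lemma~\ref{lem:smith}. A second application of Lemma~\ref{lem:transfer} proves the claim.

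Return to the original sequence. A trapping polynomial has coefficients in some $A_{q_1}$. Adjoining a root $\sigma$ to $A_{q_1}$ gives a covering of $A$. Every point of $A_{q_1}(\Omega^\circ)$ extends to $A_\infty$, so $|\sigma-s|\leq|g_q|$ on this covering for every $q$. Hence $|\sigma-s|\leq|g|$. In both cases, dividing by $g$ gives the theorem.
\end{proof}

\section{Potentials on the affine line}\label{sec:line}

\begin{art}[Potentials and energy]\label{art:potentials}
Every point of $\bA^{1,\an}_\Omega$ is the supremum seminorm $\zeta_{z,t}$ of a disc $D(z,t)$ with $t\geq0$. We write $f(z,t)$ for $f(\zeta_{z,t})$, and $f(z)$ for $f(z,0)$. A \emph{potential} is a finite sum
\[ f(z,t)=\sum_im_i\log\max(|z-s_i|,r_i,t) \]
with $s_i\in\Omega$ and $m_i,r_i>0$. It is \emph{simple of degree $d$} if there are $d$ terms, repetitions allowed, and all $m_i=1$. We then call the $D(s_i,r_i)$ the \emph{discs of $f$}. They are determined by the Riesz measure of $f$.

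Let $f'$ be a second potential, with data $m'_l,s'_l,r'_l$. For $\rho>0$, we define the \emph{energy}
\[ I_\rho(f,f')=\sum_{i,l}m_im'_l\log\max(|s_i-s'_l|,r_i,r'_l,\rho)=\sum_lm'_l\,f\bigl(s'_l,\max(r'_l,\rho)\bigr). \]
It is symmetric, and it is increasing in each argument.
\end{art}

This is a truncated form of the Deligne pairing. The use we make of it is modeled on Yamaguchi's theorem \cite{Yam} that capacities vary subharmonically in complex families.

\begin{lem}\label{lem:energy}
\begin{enumerate}
\item If a potential $f$ is the decreasing limit of potentials $f_\alpha$, then $I_\rho(f_\alpha,f_\alpha)$ decreases to $I_\rho(f,f)$.
\item Let $P_i\in\Omega[y]$ be finitely many polynomials of degree at most $e$ without a common zero. Assume that the largest absolute value of their coefficients of $y^e$ is $1$. Then $f=\log\max_i|P_i|$ is a simple potential of degree $e$, and each of its discs contains a root of some nonzero $P_i$. Moreover, write
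\[ \Res_y\Bigl(\sum_i\lambda_iP_i(y),\ \sum_i\lambda'_iP_i(y+w)\Bigr)=\sum_{l=0}^{e^2}c_l(\lambda,\lambda')\,w^l. \]
Then $I_\rho(f,f)=\max_l(\log\|c_l\|+l\log\rho)$, where $\|\cdot\|$ is the Gauss norm.
\end{enumerate}
\end{lem}

\begin{proof}
For $\alpha\geq\beta$, we have $I_\rho(f,f)\leq I_\rho(f_\alpha,f_\alpha)\leq I_\rho(f_\alpha,f_\beta)$. The last term tends with $\alpha$ to $I_\rho(f,f_\beta)=I_\rho(f_\beta,f)$, which tends with $\beta$ to $I_\rho(f,f)$. This proves (1).

For (2), give $\Omega(\lambda,\lambda',w)$ the Gauss norm with $|\lambda_i|=|\lambda'_i|=1$ and $|w|=\rho$, and extend it to an algebraic closure. The leading coefficient of $\sum\lambda'_iP_i$ has absolute value $1$. Let $p_1,\dots,p_e$ be its roots, and let $\zeta_{s_l,r_l}$ be the point of $\bA^{1,\an}_\Omega$ induced by $p_l$. Then
\[ f(z,t)=\sum_l\log\max(|z-p_l|,t)=\sum_l\log\max(|z-s_l|,r_l,t). \]
We have $r_l>0$ since $f$ is finite. If no nonzero $P_i$ had a root in $D(s_l,r_l)$, then $f(s_l,t)$ would be constant for $t$ near $r_l$, which is false.

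The element $p_l-w$ induces the point $\zeta_{s_l,\max(r_l,\rho)}$. It is algebraic over $\Omega(\lambda',w)$, so
\[ \log\Bigl|\sum_i\lambda_iP_i(p_l-w)\Bigr|=\log\max_i|P_i(p_l-w)|=f\bigl(s_l,\max(r_l,\rho)\bigr). \]
Summing over $l$ gives $\log|\Res|=I_\rho(f,f)$.
\end{proof}

\begin{prop}\label{prop:line}
Let $K$ be a complete discretely valued field and let $d\geq1$. Let $v\colon\bA^{1,\an}_K\to\R$ be a decreasing limit of functions $\frac1m\log\max_i|P_i|$ with monic $P_i\in K^\circ[y]$ of degree $md$. If $v$ is bounded below and integral, then $v=\log\max_i|Q_i|$ for polynomials $Q_i\in K[y]$ satisfying the assumptions of Lemma~\ref{lem:energy}(2) with $e=d$.
\end{prop}

\begin{proof}
Consider the regular models $\sY$ obtained from $\bP^1_{K^\circ}$ by successively blowing up closed points. Let $H$ be the pullback of the section at infinity. The values of the bounded function $v-d\log\max(|y|,1)$ at the components of the special fiber define a vertical divisor $D_\sY$. It has integer coefficients because $v$ is integral.

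The divisor $dH+D_\sY$ is relatively nef. Indeed, the analogous divisor for an approximating function is the pushforward of a semiample $\Q$-divisor on a higher model, and nefness on surfaces is preserved by pushforward and by limits.

Consider the integer $\chi(\sY)=D_\sY\cdot(2dH+D_\sY)$. It is bounded below independently of $\sY$. This holds because $2dH+D_\sY$ is nef of degree $2d$, and $D_\sY$ is bounded below by a fixed multiple of the special fiber. Let $\mu\colon\sY'\to\sY$ be the blowup of a closed point, with exceptional curve $E$. Then $D_{\sY'}=\mu^*D_\sY-aE$ for some $a\in\Z$, and $\chi(\sY')=\chi(\sY)+a^2E^2$.

Choose $\sY$ with $\chi(\sY)$ minimal. Since $E^2<0$, we have $a=0$ for all further blowups. Every divisorial point appears on such a blowup, so $v$ agrees at all divisorial points with the function defined by $dH+D_\sY$. Both functions are upper semicontinuous and increase along paths towards $\infty$. Divisorial points are dense in these paths, so the two functions agree everywhere.

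Finally, $H^1(\sY,\sO_\sY)=0$ and the fibers of $\sY$ have dimension one. By Lipman's theorem \cite[Theorem 12.1]{Lip}, a relatively nef line bundle on such a scheme is globally generated. Take for the $Q_i$ generating sections of $\sO_\sY(dH+D_\sY)$. The condition on the leading coefficients holds since $v=d\log|y|$ for $|y|>1$.
\end{proof}

\section{Integral psh functions on polydiscs}\label{sec:polydisc}

Let $n\geq1$. Throughout this section, we assume the following induction hypothesis.
\begin{itemize}
\item[$(*)$] On a normal boundaryless space of pure dimension $n-1$ over any complete discretely valued field, every locally bounded psh function with bounded denominators is $\Q$-PL.
\end{itemize}

\begin{thm}\label{thm:polydisc}
Let $u\colon\bB^n\to\R$ be bounded, integral, and a decreasing limit of FS functions. Then $u$ is $\Q$-PL on $\bB^n_\theta$ for every $\theta=|\pi|^{1/l}$ with $l\geq1$.
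\end{thm}

\begin{art}[Extension of scalars]
We may assume that $\tilde k$ is algebraically closed. Indeed, let $k'$ be the completion of an algebraic extension of $k$ with the same value group and with algebraically closed residue field. The pullback of $u$ to $k'$ is integral. If it is $\Q$-PL on the polydisc of radius $\theta$, then it is a difference of FS functions there. By \ref{sub:PL}(1), these can be defined by polynomials over a finite normal extension of $k$. Averaging over the automorphisms of this extension and using Lemma~\ref{lem:invariant}, we see that $u$ is $\Q$-PL on $\bB^n_\theta$.
\end{art}

\begin{art}[Extension to a family of lines]\label{art:extension}
Let $y_1,\dots,y_n$ be the coordinates and put $y=y_n$. Let $B\subset\bB^{n-1}$ be the open unit polydisc in the other coordinates. Adding an integer multiple of $\log|\pi|$, we may assume $-C\leq u<0$. Choose an integer $d$ with $d\log\theta\leq-C$, and define $v$ on $\bB^{n-1}\times\bA^{1,\an}$ by
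\[ v=\max(u,d\log|y|)\quad\text{if }|y|\leq1,\qquad v=d\log|y|\quad\text{if }|y|\geq1. \]
Then $v$ is integral, $v\geq\max(-C,d\log|y|)$, and $v=u$ for $|y|\leq\theta$.

By compactness, the FS functions $\frac1m\log\max_i|f_i|$ decreasing to $u$ are eventually negative. The Weierstrass preparation theorem then writes $y^{md}+f_i$ as a unit of absolute value $1$ times a monic polynomial $P_i$ in $y$ of degree $md$, with coefficients in $k^\circ\langle y_1,\dots,y_{n-1}\rangle$. With $P_0=y^{md}$, we conclude that $v$ is a decreasing limit of functions
\begin{equation}\label{eq:approx}
\tfrac1m\log\max_i|P_i|,\qquad P_i\text{ monic of degree }md.
\end{equation}

For an $\Omega$-valued point $b$ of $B$, or of a space over $B$, let $v_b$ be the pullback of $v$ to $\bA^{1,\an}_\Omega$. If $x\in B$ is divisorial, then the divisorial points of the fiber over $x$ are divisorial in the total space. So Proposition~\ref{prop:line} shows that, for $b$ over $x$,
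\begin{equation}\label{eq:divisorial}
v_b=\log\max_i|Q_i|,\qquad Q_i\in\sH(b)[y],\quad\deg Q_i\leq d,
\end{equation}
with $Q_i$ as in Lemma~\ref{lem:energy}(2).
\end{art}

\begin{lem}\label{lem:sections}
Let $Y$ be normal and boundaryless of pure dimension $n-1$, with a morphism $Y\to B$ which maps divisorial points to divisorial points. Let $\sigma\in\sO(Y)$. Then
\[ F^\sigma_j(b)=\inf_{t>0}\bigl(v_b(\sigma(b),t)-(d-j)\log t\bigr),\qquad0\leq j\leq d, \]
defines a $\Q$-PL function on $Y$. For all $b\in Y(\Omega)$ and $t>0$, we have
\begin{equation}\label{eq:legendre}
v_b(\sigma(b),t)=\max_{0\leq j\leq d}\bigl(F^\sigma_j(b)+(d-j)\log t\bigr).
\end{equation}
\end{lem}

\begin{proof}
Expanding the $P_i$ of \eqref{eq:approx} around $\sigma$, we see that $v_b(\sigma(b),e^\tau)$ is a function on $Y\times\R$ of the kind considered in Lemma~\ref{lem:kiselman}. It is at least $\max(-C,d\tau)$, so $F^\sigma_j\geq-C$. Hence $F_j^\sigma$ is psh and locally bounded.

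At divisorial points, we expand the $Q_i$ of \eqref{eq:divisorial} around $\sigma$ instead. This shows that \eqref{eq:legendre} holds there and, by \eqref{eq:LP}, that $d!\,F^\sigma_j$ is integral. So $F^\sigma_j$ is $\Q$-PL by $(*)$. For fixed $t\in|\pi|^\Q$, the left side of \eqref{eq:legendre} is $\Q$-PL for the same reasons. Both sides are thus continuous on $Y$, and they agree by density of the divisorial points. The case of arbitrary $t$ follows since both sides are convex in $\log t$.
\end{proof}

\begin{art}[\'Etale neighborhoods]\label{art:etale}
Let $Y$ be as in Lemma~\ref{lem:sections} and let $b\in Y(\Omega)$ lie over $x$. Let finitely many $z_\nu\in\Omega$ be separable algebraic over $\sH(b)$. By \cite[Theorem 3.4.1]{Ber93}, there is a finite \'etale cover $Y'$ of an open neighborhood of $x$, with a single point $x'$ over $x$, and a lift $b'$ of $b$ such that $\sH(b')$ contains the $z_\nu$. The local ring at $x'$ has dense image in $\sH(x')$. After shrinking, we therefore find $\sigma_\nu\in\sO(Y')$ with $\sigma_\nu(b')$ as close to $z_\nu$ as we like. Lemma~\ref{lem:sections} applies to $Y'$.
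\end{art}

\begin{lem}\label{lem:discs}
For every $b\in B(\Omega)$, the function $v_b$ is a simple potential of degree $d$. Its discs $D(s_i,r_i)$ satisfy $|s_i|\leq1$ and $e^{-C}\leq r_i\leq1$. For $t>r_i$, the disc $D(s_i,t)$ meets the separable closure $K^s$ of $\sH(b)$ in $\Omega$.
\end{lem}

\begin{proof}
Consider $v_b(z,t)$ as a convex function of $\log t$. If $z\in K^s$, it has integer slopes by \eqref{eq:legendre} and \ref{art:etale}. Let $z\in\Omega$ be arbitrary, at distance $\delta$ from $K^s$. For $t>\delta$ we can move the center $z$ into $K^s$. For $t<\delta$, the disc $D(z,t)$ contains no element algebraic over $\sH(b)$, because $K^s$ is dense in the algebraic closure. So it contains no root of the $P_i$, and $v_b(z,t)$ is constant for $t<\delta$. Hence all right slopes are integers.

The function $v_b$ is subharmonic, as a decreasing limit of subharmonic functions \cite[Chapter 8]{BR}. Its right slopes are the masses of the closed discs for its Riesz measure. This measure has mass $d$ and is supported in the unit disc. It gives integer mass to every open disc with finitely many closed discs removed, and these sets form a basis of the topology. So it is a sum of $d$ Dirac masses at points $\zeta_{s_i,r_i}$, with $r_i>0$ as $v_b$ is finite. The difference between $v_b$ and the corresponding simple potential is harmonic and vanishes for $|y|>1$. It is therefore zero.

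All terms of $v_b(s_i)$ are nonpositive, so $\log r_i\geq v_b(s_i)\geq-C$. Finally, $v_b(s_i,t)$ is strictly increasing for $t>r_i$, so $s_i$ has distance at most $r_i$ from $K^s$.
\end{proof}

It follows that $F_j^\sigma-F_{j-1}^\sigma$ is the $j$-th largest of the numbers $\log\max(|\sigma-s_i|,r_i)$. Now put
\[ \delta_{ii'}=\max(|s_i-s_{i'}|,r_i,r_{i'}),\qquad1\leq i,i'\leq d. \]
Let $\rho_1(b)\geq\dots\geq\rho_{d^2}(b)$ be these numbers in decreasing order, and let $\rho_0=1$.

\begin{lem}\label{lem:radii}
The functions $\log\rho_j$ are $\Q$-PL on $B$.
\end{lem}

\begin{proof}
We have $I_\rho(v_b,v_b)=\sum_{j=1}^{d^2}\log\max(\rho_j(b),\rho)$, and hence
\[ E_j(b):=\inf_{\rho>0}\bigl(I_\rho(v_b,v_b)-(d^2-j)\log\rho\bigr)=\log\rho_1(b)+\dots+\log\rho_j(b). \]
Apply Lemma~\ref{lem:energy} to \eqref{eq:approx}. The coefficients of the resultants are analytic functions on $B$. So $I_{e^\tau}(v_b,v_b)$ satisfies the assumption of Lemma~\ref{lem:kiselman}, and $E_j$ is a bounded psh function on $B$. Applying Lemma~\ref{lem:energy}(2) to \eqref{eq:divisorial} and using \eqref{eq:LP}, we see that $(d^2)!\,E_j$ is integral. We conclude by $(*)$.
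\end{proof}

Let $A_0$ be the chart with $U(A_0)=\bB^{n-1}_\theta$ obtained by normalizing $k^\circ[y_i,y_i^l/\pi]_{i<n}$. For a chart $A$ over $A_0$, let $Y(A)$ be the preimage of $B$ in $(\Spec A[1/\pi])^\an$. It contains $U(A)$, and Lemma~\ref{lem:sections} applies to it. A \emph{local section} is a pair $(A,\sigma)$ with $A$ a chart over $A_0$ and $\sigma\in A[1/\pi]$. Its \emph{values} at $b\in A_0(\Omega^\circ)$ are the elements $\sigma(b')$ for the lifts $b'\in A(\Omega^\circ)$ of $b$. There may be none.

\begin{prop}\label{prop:centers}
For $0\leq j\leq d^2$, there are finitely many local sections with the following property. For every $b\in A_0(\Omega^\circ)$ and every $i$, the disc $D(s_i,\max(r_i,\rho_j(b)))$ contains a value at $b$ of one of them.
\end{prop}

\begin{proof}
For $j=0$, take $(A_0,0)$. Assume the claim for some $j<d^2$, and write $\rho=\rho_j$ and $\rho'=\rho_{j+1}$. We keep the local sections already found. They suffice at points $b$ with $\rho'=\rho$.

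If $\rho'<\rho$ at $b$, let $J(b)=\{i\mid r_i\leq\rho'\}$. No $\delta_{ii'}$ lies strictly between $\rho'$ and $\rho$. So $r_i\geq\rho$ for $i\notin J(b)$, and the old sections suffice for these indices. Call $i,i'\in J(b)$ \emph{equivalent} if $|s_i-s_{i'}|\leq\rho'$. Inequivalent indices satisfy $|s_i-s_{i'}|\geq\rho$. Counting the pairs with $\delta_{ii'}\leq\rho'$, we find that the sizes $n_\nu$ of the equivalence classes satisfy
\begin{equation}\label{eq:count}
\sum_\nu n_\nu^2=d^2-j.
\end{equation}

\medskip\noindent\textbf{Choice of a coordinate.}
Let $(A,\sigma)$ be one of the old sections. By Lemma~\ref{lem:radii} and \ref{art:charts}, after passing to a covering we may assume $\rho=|\gamma|$ and $\rho'=|\gamma g|$ for units $\gamma,g$ of $A[1/\pi]$. Fix $c_0,\dots,c_d\in k^\circ$ with distinct residues, and let $\tau$ be one of the functions $\sigma+c_a\gamma$. We say that $\tau$ is \emph{free} at $b$ if $\max(|\tau-s_i|,r_i)\geq\rho$ for all $i$.

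Each index $i$ excludes at most one of the $d+1$ choices, so at every point some $\tau$ is free. If moreover $i\in J(b)$ and $|\sigma-s_i|\leq\rho$, then $|\tau-s_i|=\rho$. Freeness is the condition $F^\tau_d-F^\tau_{d-1}\geq\log\rho$. By \ref{art:charts}, the locus where it holds is the image of finitely many charts over $A$.

We are reduced to the following task. Given a chart $A$ on which $\tau$ is everywhere free, find finitely many local sections which have a value in $D(s_i,\rho')$ whenever $b\in A(\Omega^\circ)$, $\rho'<\rho$, $i\in J(b)$ and $|s_i-\tau|=\rho$.

\medskip\noindent\textbf{Symmetric functions of the centers.}
We define maps $a_1,\dots,a_d\colon A(\Omega^\circ)\to\Omega^\circ$. If $\rho'=\rho$ at $b$, they are zero. Otherwise, choose representatives $i_1,\dots,i_m$ of the classes in $J(b)$ and put
\begin{equation}\label{eq:poly}
w_\nu=\frac{\gamma}{s_{i_\nu}-\tau}\in\Omega^\circ,\qquad T^{d-m}\prod_{\nu=1}^m(T-w_\nu)=T^d+\sum_{e=1}^da_e(b)T^{d-e}.
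\end{equation}
Moving the $s_{i_\nu}$ by at most $t<\rho$ changes the $w_\nu$, and hence the $a_e$, by at most $t/\rho$. Note that $\rho'/\rho=|g|$.

\smallskip
\textit{Claim: The maps $a_e/g$ are exact and approximable.}
\smallskip

Over a divisorial point, each disc of $v_b$ has a center algebraic over $\sH(b)$, by \eqref{eq:divisorial} and Lemma~\ref{lem:energy}(2). This gives exactness.

Let $x\in U(A)$ and $\lambda>1$. If $\rho'(x)=\rho(x)$, then $|a_e/g|\leq\lambda$ near $x$, and we take $Q=T$. Otherwise choose $t$ such that
\begin{equation}\label{eq:t}
\rho'<t<\min(\lambda\rho',\rho)
\end{equation}
at $x$, and choose $b$ over $x$. Lemma~\ref{lem:discs} and \ref{art:etale} give a finite \'etale cover $Y'\to W$ of a neighborhood of $x$ in $Y(A)$, a lift $b'$ of $b$, and functions $\sigma_1,\dots,\sigma_m$ with $|\sigma_\nu(b')-s_{i_\nu}|<t$.

At $b'$, exactly $n_\nu$ of the numbers $\max(|\sigma_\nu-s_i|,r_i)$ are less than $t$, and the others are at least $\rho>t$. Arranged in decreasing order, these numbers are continuous on $Y'$ by Lemma~\ref{lem:sections}. After shrinking $W$, exactly $n_\nu$ of them are less than $t$ at every point of $Y'$. We may also assume that \eqref{eq:t} holds on $W$, that $|\sigma_\nu-\sigma_\mu|>t$ for $\nu\neq\mu$, and that $\sigma_\nu-\tau$ is invertible.

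Let $c\in Y'(\Omega)$ lie over $U(A)$. By \eqref{eq:t}, the $n_\nu$ indices just counted form an equivalence class of $J(c)$, and different $\nu$ give different classes. Since \eqref{eq:count} holds at both $b$ and $c$, there are no other classes. Define $\alpha_e\in\sO(Y')$ by \eqref{eq:poly}, with $\sigma_\nu$ in place of $s_{i_\nu}$. Then
\[ |\alpha_e(c)-a_e(c)|\leq t/\rho<\lambda|g|. \]
So the characteristic polynomial of $\alpha_e/g$ over $W$ has the required property. This proves the claim.

\medskip\noindent\textbf{Lifting the centers.}
We apply Theorem~\ref{thm:lifting} successively to $a_1/g,\dots,a_d/g$. After passing to a covering, we get $\beta_e\in A[1/\pi]$ with $|\beta_e-a_e|\leq|g|$. After a further covering, $T^d+\sum\beta_eT^{d-e}$ splits into linear factors over $A[1/\pi]$.

Let $b$ and $i$ be as in our task, and let $i_\nu$ represent the class of $i$. Then $|g|<1$ and $|w_\nu|=1$. For $\mu\neq\nu$, we have
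\[ |w_\nu-w_\mu|=|s_{i_\mu}-s_{i_\nu}|/|s_{i_\mu}-\tau|=1. \]
So $w_\nu$ is a simple root of \eqref{eq:poly} modulo the maximal ideal. By Hensel's lemma, one of the roots $\omega\in A[1/\pi]$ of $T^d+\sum\beta_eT^{d-e}$ satisfies $|\omega(b)-w_\nu|\leq|g|$. Then $b$ extends to $A[\omega^{-1}]$, and $\tau+\gamma/\omega$ takes at $b$ a value in $D(s_i,\rho')$. The local sections $(A[\omega^{-1}],\tau+\gamma/\omega)$, for the nonzero roots $\omega$, complete the induction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:polydisc}]
We have $\rho_{d^2}\leq r_i$ for all $i$. So Proposition~\ref{prop:centers} gives finitely many local sections $(A,\sigma)$ whose values meet every disc of every $v_b$. For each of them, consider the $\Q$-PL function
\[ \Phi_\sigma=\max_{0\leq j\leq d}\bigl(F_j^\sigma+(d-j)\log|y-\sigma|\bigr) \]
on $U(A)\times\bB^1_\theta$. By \eqref{eq:legendre}, its value at $(b,z)$ is $v_b(z,|z-\sigma(b)|)\geq v_b(z)$.

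Given an $\Omega$-valued point $(b,z)$ of $\bB^n_\theta$, choose the centers $s_i$ among the values of our sections. If $s_i$ is closest to $z$, then $v_b(z,|z-s_i|)=v_b(z)$. Hence, for every $x\in\bB^n_\theta$,
\begin{equation}\label{eq:min}
u(x)=\min\{\Phi_\sigma(x')\mid x'\in U(A)\times\bB^1_\theta\text{ lies over }x\},
\end{equation}
where $(A,\sigma)$ runs through our sections. It follows that each set $\{u\leq c\}$ is a finite union of images of compact sets, hence closed. As $u$ is also upper semicontinuous, it is continuous on $\bB^n_\theta$.

Suppose that $x$ is a norm on $k[y_1,\dots,y_n]$. Then each $x'$ in \eqref{eq:min} is a norm on $A[y]$. By \ref{sub:PL}(1) and (2), $\Phi_\sigma(x')$ is one of finitely many expressions $a\log|h(x')|$, with $a\in\Q$ and $h\in\Frac(A[y])^\times$ independent of $x'$. Each $h$ satisfies a nontrivial equation $\sum_ec_eh^e=0$ with $c_e\in k[y_1,\dots,y_n]$. Two of its nonzero terms must have the same absolute value at $x'$. We obtain a finite list of expressions
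\begin{equation}\label{eq:list}
a\,(\log|c|-\log|c'|),\qquad a\in\Q,\quad c,c'\in k[y_1,\dots,y_n]\setminus\{0\},
\end{equation}
such that $u$ agrees with one of them at each norm in $\bB^n_\theta$.

Choose $r\in|k^\times|$ with $r\leq\min(\theta,e^{-C})$. By Lemma~\ref{lem:discs}, the value of $u$ at an $\Omega$-valued point of $\bB^n_\theta$ does not change if we move the last coordinate by at most $r$. By symmetry, the same holds for each coordinate. Therefore $u(x)=u(x^r)$ for every $x\in\bB^n_\theta$, where $x^r$ is the norm defined by
\[ |c(x^r)|=\max_I|c_I(x)|\,r^{|I|},\qquad c(y_1+T_1,\dots,y_n+T_n)=\sum_Ic_IT^I. \]
For $c\neq0$, the function $x\mapsto\log|c(x^r)|$ is FS. Evaluating \eqref{eq:list} at $x^r$, we get finitely many $\Q$-PL functions on $\bB^n_\theta$ such that $u$ agrees with one of them at every point. We conclude by Lemma~\ref{lem:selection}.
\end{proof}

\section{The characterization of semipositive PL functions}\label{sec:main}

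\begin{thm}\label{thm:main}
Let $X$ be a normal boundaryless strictly $k$-analytic space and let $u\colon X\to\R$ be a locally bounded psh function. The following conditions are equivalent.
\begin{enumerate}
\item The function $u$ has bounded denominators.
\item The function $u$ is $\Q$-PL.
\item The function $u$ is a semipositive $\Q$-PL function.
\end{enumerate}
\end{thm}

\begin{proof}
Clearly (3) implies (2) and (2) implies (1). If (2) holds, then by Dini's lemma $u$ is locally a uniform limit of a sequence of semipositive $\Q$-PL functions. A PL function which is such a limit is semipositive \cite[Section 5]{GR}, so (3) holds.

We show that (1) implies (2) by induction on the local dimension $n$. The case $n=0$ is trivial, so we may use Theorem~\ref{thm:polydisc}. Let $x\in X$. Choose a connected strictly affinoid neighborhood $V$ on which $u$ is bounded, is a decreasing limit of FS functions, and has an integral multiple. By Noether normalization, there is a finite surjective morphism $\varphi=(\varphi_1,\dots,\varphi_n)\colon V\to\bB^n$. Since $x\notin\partial V$, the residue classes of the $\varphi_i(x)$ are algebraic over $\tilde k$ \cite[Section 2.5]{Ber90}. Composing each $\varphi_i$ with a suitable monic polynomial over $k^\circ$, we may assume that $|\varphi_i(x)|<\theta$ for all $i$ and some $\theta=|\pi|^{1/l}$.

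Let $Y$ be the normalization of $V$ in a normal closure of $\Frac\sO(V)$ over $\Frac\sO(\bB^n)$. It is a strictly affinoid space finite over $\bB^n$. Let $G$ be its automorphism group over $\bB^n$, and write $u$ also for the pullback to $Y$. For $0\leq j\leq\#G$, put
\[ S_j=\max_{J\subset G,\ \#J=j}\ \sum_{\gamma\in J}u\circ\gamma. \]
By Lemma~\ref{lem:invariant}, $S_j$ descends to a bounded decreasing limit of FS functions on $\bB^n$. A multiple of $S_j$ is integral on $\bB^n$, since the ramification indices at divisorial points are bounded by the degree of $Y\to\bB^n$. By Theorem~\ref{thm:polydisc}, $S_j$ is $\Q$-PL on $\bB^n_\theta$.

Over $\bB^n_\theta$, the upper semicontinuous functions $u\circ\gamma$ have the continuous sum $S_{\#G}$. So each of them is continuous, and $u$ is continuous on the affinoid neighborhood $\varphi^{-1}(\bB^n_\theta)$ of $x$. At every point of this neighborhood, $u$ agrees with one of the functions $(S_j-S_{j-1})\circ\varphi$. By Lemma~\ref{lem:selection}, $u$ is $\Q$-PL there.
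\end{proof}

\begin{lem}\label{lem:rigid}
Let $u$ be a continuous function on a normal strictly $k$-analytic space. If $u(x)\in\log|\sH(x)^\times|$ for all rig-points $x$, then $u$ is integral.
\end{lem}

\begin{proof}
Let $x$ be divisorial and let $V$ be any strictly affinoid neighborhood. Choose a normal formal model of $V$ on which $x$ corresponds to a component $E$ of the special fiber, of multiplicity $e$. At a general closed point of $E$, the model is regular and has regular parameters $z_0,\dots,z_n$ such that $\pi$ is a unit times $z_0^e$. The equations $z_1=\dots=z_n=0$ define a rig-point $x'\in V$ with
\[ |\sH(x')^\times|=|\pi|^{\Z/e}=|\sH(x)^\times|. \]
As $V$ is arbitrary, $u(x)$ lies in the closure of the discrete group $\log|\sH(x)^\times|$.
\end{proof}

\begin{cor}\label{cor:metric}
Let $L$ be a line bundle on a normal projective variety $X$ over $k$. A continuous semipositive metric on $L$ is a model metric if and only if there is $N\geq1$ with $\|s\|^N\in|k(x)^\times|$ for all closed points $x$ and all nonzero $s\in L(x)$.
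\end{cor}

\begin{proof}
A metric induced by a model of $L^{\otimes N}$ satisfies the condition. Conversely, assume the condition and let $s$ be a local frame of $L$. Then $u=-\log\|s\|$ is continuous and psh, and $Nu$ is integral by Lemma~\ref{lem:rigid}. So $u$ is $\Q$-PL by Theorem~\ref{thm:main}. On a projective variety, a metric with $\Q$-PL local potentials is a model metric \cite[Section 2]{GM}.
\end{proof}

In the limit theorem of \cite{GR}, the limit is assumed to be PL. For $\Z$-PL functions and uniform or decreasing convergence, this assumption can now be dropped.

\begin{cor}\label{cor:dcc}
Let $(h_\alpha)$ be a net of semipositive $\Z$-PL functions on a normal boundaryless strictly $k$-analytic space.
\begin{enumerate}
\item If the net converges locally uniformly, then its limit is a semipositive $\Q$-PL function.
\item If the net is decreasing and locally bounded below, then it is eventually constant on each compact set.
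\end{enumerate}
\end{cor}

\begin{proof}
In both cases the limit $h$ is psh and locally bounded. It is integral because the value groups at divisorial points are discrete. So $h$ is a semipositive $\Q$-PL function by Theorem~\ref{thm:main}.

For (2), cover the compact set by finitely many strictly affinoid domains on which a multiple of $h$ is of the form $\log|f|$. On each of them, $h_\alpha-h$ is nonnegative and semipositive. By discreteness, it eventually vanishes on the Shilov boundary. It then vanishes identically by \ref{sub:PL}(3).
\end{proof}

\begin{rem}\label{rem:sharp}
The assumptions on $X$ and $k$ are needed. Let $c_1,c_2,\ldots\in k^\circ$ have distinct residues. Then $\sum_i\log\max(|y-c_i|,|\pi|)$ is bounded, psh and integral on the closed unit disc, but it is discontinuous at the Gauss point. Over $\mathbf C_p$, with $\log|p|=-1$, the function $(\log|y|)^2$ on $\mathbf G_{\rm m}^\an$ is psh and takes rational values at all divisorial points, but it is not PL.
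\end{rem}

\section{Integral b-divisors and Zariski decompositions}\label{sec:bdiv}

Let $X$ be a normal projective variety over an algebraically closed field $F$ of any characteristic.

\begin{art}
A \emph{b-divisor} $W$ assigns a real number $\ord_E(W)$ to each prime divisor $E$ over $X$, with finite support on each birational model. It is \emph{$\Q$-Cartier} if these are the coefficients of the pullbacks of a $\Q$-Cartier divisor on one projective birational model. It is \emph{semiample} if this divisor can be chosen semiample. Equivalently, there are $m\geq1$ and finitely many $f_i\in F(X)^\times$ with $m\ord_E(W)=-\min_i\ord_E(f_i)$ for all $E$. Decreasing limits of semiample b-divisors are the counterpart of psh functions; see \cite[Section 6]{BJ} for the relation with nef b-divisors.
\end{art}

\begin{thm}\label{thm:bdiv}
Let $W$ be a b-divisor which is a decreasing limit of semiample b-divisors $W_\alpha$. If $NW$ has integer coefficients for some $N\geq1$, then $W$ is $\Q$-Cartier.
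\end{thm}

\begin{proof}
Passing to a tail of the net, we find a very ample divisor $D$ on $X$ with $W_\alpha\leq D$ for all $\alpha$. The functions $f_i$ defining $W_\alpha$ then lie in $H^0(X,mD)$. Let $(g_j)$ be a basis of $H^0(X,D)$, and let $k=F(\!(t)\!)$ with $\log|t|=-1$. On $X_k^\an$, consider
\[ \phi_\alpha=\max\Bigl(\tfrac1m\log\max_i|f_i|-\log\max_j|g_j|,\ -1\Bigr). \]
For a local frame $g$ of $\sO(D)$, the function $\phi_\alpha+\log\max_j|g_j/g|$ is FS.

By Abhyankar's inequality, a divisorial point $x$ of $X_k^\an$ induces on $F(X)$ a valuation $c\ord_E$ with $c\geq0$. Here $c\in\log|\sH(x)^\times|$, and
\[ \phi_\alpha(x)=\max\bigl(c\ord_E(W_\alpha-D),-1\bigr). \]
So the net $(\phi_\alpha)$ is decreasing at divisorial points, and hence everywhere. Its limit $\phi$ is bounded and $N\phi$ is integral. Theorem~\ref{thm:main}, applied to $\phi+\log\max_j|g_j/g|$, shows that $\phi$ is $\Q$-PL.

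Thus $\phi$ is given by a vertical $\Q$-Cartier divisor on a blowup of $X\times\Spec F[\![t]\!]$. So $m\phi=\log|\mathfrak a|-\log|\mathfrak a'|$ for some $m\geq1$ and two ideals containing a power of $t$. Generating these ideals by sections of a common ample line bundle, we find finitely many polynomials $h_i=\sum_lh_{il}t^l$ and $h'_j=\sum_lh'_{jl}t^l$ over $F(X)$ such that $m\phi=\log\max_i|h_i|-\log\max_j|h'_j|$ at divisorial points.

Evaluate this at the Gauss extension of $c\ord_E$, with $c>0$ rational and small. We get
\[ mc\ord_E(W-D)=\min_{j,l}\bigl(c\ord_E(h'_{jl})+l\bigr)-\min_{i,l}\bigl(c\ord_E(h_{il})+l\bigr). \]
Let $l_0$ and $l_0'$ be the smallest exponents occurring in the $h_i$ and in the $h'_j$. They do not depend on $E$. Comparing slopes at $c=0$ gives
\[ m\ord_E(W-D)=\min_j\ord_E(h'_{jl'_0})-\min_i\ord_E(h_{il_0}) \]
for all $E$. Hence $W$ is $\Q$-Cartier.
\end{proof}

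Now let $X$ be smooth and let $D$ be a big divisor. Let $\mathfrak a_m$ be the base ideal of $|mD|$, and let $\sigma_E(D)=\lim_m\ord_E(\mathfrak a_m)/m$ be the asymptotic order of vanishing along $E$. A \emph{rational Zariski decomposition} on a normal projective birational model $\mu\colon X'\to X$ is a decomposition $\mu^*D=P+Z$ into $\Q$-Cartier $\Q$-divisors, with $P$ nef, $Z$ effective, and $H^0(X',mP)=H^0(X,mD)$ for all sufficiently divisible $m$.

\begin{cor}\label{cor:zariski}
The divisor $D$ has a rational Zariski decomposition on some birational model if and only if there is $N\geq1$ with $N\sigma_E(D)\in\Z$ for all prime divisors $E$ over $X$.
\end{cor}

\begin{proof}
The asymptotic orders of a nef and big divisor vanish. So a Zariski decomposition gives $\sigma_E(D)=\ord_E(Z)$, and we take $N$ such that $NZ$ is Cartier.

For the converse, let $\mathfrak b_m$ be the asymptotic multiplier ideal of $mD$ in characteristic zero, and the asymptotic test ideal in characteristic $p$. We use the following properties; see \cite[Chapter 11]{Laz} and \cite{Mus,BST}.
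\begin{enumerate}
\item We have $\mathfrak a_m\subset\mathfrak b_m$ and $\mathfrak b_{2m}\subset\mathfrak b_m^2$.
\item We have $\ord_E(\mathfrak b_m)\geq m\sigma_E(D)-A_X(E)$, where $A_X$ is the log discrepancy.
\item For a fixed effective divisor $H$, all sheaves $\mathfrak b_m\otimes\sO(mD+H)$ are globally generated.
\end{enumerate}
As $m$ runs through the powers of $2$, the b-divisors with coefficients $\ord_E(D+H/m)-\ord_E(\mathfrak b_m)/m$ are therefore semiample and decreasing. Their limit has coefficients $\ord_E(D)-\sigma_E(D)$. By Theorem~\ref{thm:bdiv}, it is given by a $\Q$-Cartier divisor $P$ on some model $X'$.

By construction, $Z=\mu^*D-P$ is effective, $mP$ and $mD$ have the same sections, and all asymptotic orders of $P$ vanish. The last property also holds for the pullback of $P$ to a smooth projective alteration \cite{dJ96}, since divisorial valuations restrict to divisorial valuations. On a smooth projective variety, a big divisor with vanishing asymptotic orders is nef \cite{ELMNP,Mus}. Hence $P$ is nef.
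\end{proof}

\end{document}
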